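\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Compressible Navier--Stokes equations in critical $L^3$ spaces]{Global existence for the compressible Navier--Stokes equations in critical $L^3$ spaces}
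\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional barotropic Navier--Stokes system has global solutions for small data in critical Besov spaces built on $L^3$, with no square integrability imposed on the low frequencies. The proof rests on a Carleson-type bound for the sound waves, and $3$ is the largest exponent for which that bound holds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the global solvability, near a state of rest, of the barotropic Navier--Stokes equations
\begin{equation}\label{eq:cns}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)=\cA u,
\end{array}\right.
\qquad (\rho,u)|_{t=0}=(\rho_0,u_0),
\end{equation}
in $\R^3$. Here $\cA=\mu\Delta+(\nu-\mu)\nabla\dv$ with constants $\mu,\nu>0$, and the pressure $P$ is smooth on $(0,\infty)$ with $P'(1)>0$. We choose units in which $P'(1)=1$, and write $a=\rho-1$ and $a_0=\rho_0-1$.

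For incompressible fluids, a global solution exists as soon as $u_0$ is small in one of many norms that are invariant under $u_0\mapsto\lambda u_0(\lambda\,\cdot)$. This was proved for $L^3$ by T.~Kato \cite{K84}, for Morrey spaces by Kato \cite{K92} and M.~Taylor \cite{T92}, and for $\mathrm{BMO}^{-1}$ by H.~Koch and D.~Tataru \cite{KT}. A compressible fluid also carries sound. In the linearisation of \eqref{eq:cns} the density satisfies
\begin{equation}\label{eq:lin}
\partial_t^2a-\Delta a-\nu\Delta\partial_ta=0,
\end{equation}
so its low frequencies evolve essentially by $e^{\pm it|D|}e^{\nu t\Delta/2}$. The Fourier integral operator $e^{it|D|}$ is unbounded on $L^p$ for $p\neq2$ (see \cite{Br}), and the heat factor does not restore a bound that is uniform in time (see \cite{HZ}). For this reason the global theory in critical spaces has been built with the low frequencies in $L^2$, although the local theory \cite{D14} needs no such assumption. The question we address is whether the assumption can be dropped, and in particular whether Kato's theorem has a compressible counterpart. We use the following spaces.

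\begin{defn}
Fix a smooth radial $\chi\colon\R^3\to[0,1]$ which equals one for $|\xi|\leq1$ and vanishes for $|\xi|\geq2$. Put $\dot\Delta_j=\chi(2^{-j}D)-\chi(2^{1-j}D)$, $\Delta_0=\chi(D)$, and $\Delta_j=\dot\Delta_j$ for $j\geq1$. The \emph{Besov norms} are
\[
\|f\|_{B^s_{p,1}}=\sum_{j\geq0}2^{js}\|\Delta_jf\|_{L^p},\qquad
\|f\|_{\dot B^s_{p,1}}=\sum_{j\in\Z}2^{js}\|\dot\Delta_jf\|_{L^p}.
\]
\end{defn}

\begin{defn}
The \emph{large scale Morrey norm} $\|f\|_{\cM}$ is the supremum of $r^{-1/2}\|f\|_{L^2(Q)}$ over all cubes $Q$ of side $r\geq1$. We set $\|f\|_{\cM^k}=\sum_{j\leq k}\|\nabla^jf\|_{\cM}$.
\end{defn}

H\"older's inequality gives $\|f\|_{\cM}\leq\|f\|_{L^3}$. Our main result answers the question affirmatively.

\begin{thm}\label{thm:main}
There are $\eps_0,C>0$, depending only on $\mu$, $\nu$ and $P$, such that if
\[
\|a_0\|_{B^1_{3,1}}+\|u_0\|_{B^0_{3,1}}\leq\eps\leq\eps_0,
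\]
then \eqref{eq:cns} has a global solution with
\[
a\in C([0,\infty);B^1_{3,1}),\qquad u\in C([0,\infty);B^0_{3,1})\cap L^1_{\mathrm{loc}}([0,\infty);B^2_{3,1}).
\]
It satisfies
\begin{equation}\label{eq:decay}
\|a(t)\|_{L^\infty}+\int_t^{t+1}\|u(s)\|_{W^{1,\infty}}\dd s\leq C\eps(1+t)^{-1/4}
\end{equation}
and, for all $x\in\R^3$, $T\geq1$ and $r\geq\sqrt T$,
\begin{equation}\label{eq:carleson}
\int_0^T\!\!\int_{B(x,r)}\big(a^2+|u|^2\big)\dd y\dd t\leq C\eps^2\,Tr.
\end{equation}
If in addition $u_0\in\dot B^0_{3,1}$, this is the unique local solution of \cite{D14}, which is therefore global.
\end{thm}

By Bernstein's inequality, the theorem applies whenever
\begin{equation}\label{eq:pure}
\|a_0\|_{\dot B^{3/p-1}_{p,1}}+\|a_0\|_{\dot B^{3/p}_{p,1}}+\|u_0\|_{\dot B^{3/p-1}_{p,1}}
\end{equation}
is small for some $1\leq p\leq3$. For smoother data we can go beyond $L^3$.

\begin{thm}\label{thm:morrey}
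There are $\eps_0,C>0$ such that if $\|(a_0,u_0)\|_{\cM^7}\leq\eps\leq\eps_0$, then \eqref{eq:cns} has a global classical solution which satisfies \eqref{eq:carleson} and
\begin{equation}\label{eq:decay4}
\|(a,u)(t)\|_{W^{4,\infty}}\leq C\eps(1+t)^{-1/4}.
\end{equation}
It is the only solution for which $\rho$, $1/\rho$ and $u$ are bounded in $W^{2,\infty}$ on bounded time intervals.
\end{thm}

Let us place these results next to the earlier ones. A.~Matsumura and T.~Nishida \cite{MN} obtained global solutions for small data in $H^3$, and R.~Danchin \cite{D00} did so when \eqref{eq:pure} is small with $p=2$. F.~Charve and Danchin \cite{CD}, Q.~Chen, C.~Miao and Z.~Zhang \cite{CMZ}, B.~Haspot \cite{Ha}, and Danchin and L.~He \cite{DH} placed the high frequencies in $L^p$, keeping at least the acoustic part of the low frequencies in $\dot B^{1/2}_{2,1}$. The closest work known to us is that of Z.~Guo, Z.~Song and M.~Yang \cite{GSY}. They allow low frequencies in $L^q$ with $q>2$, but in a norm stronger than the scale invariant one, to pay for the growth of the linear flow in $L^q$. Theorem \ref{thm:main} differs from these results in three ways. First, it leaves $L^2$ with no loss in scaling. Second, it reaches Kato's exponent: of the low frequencies it asks only smallness in $L^3$, without summability of the dyadic pieces. Third, it yields \eqref{eq:carleson}, which for $r=\sqrt T$ is the Carleson measure condition of \cite{KT}.

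We show that \eqref{eq:carleson} fails if $\eps$ is replaced by the norm \eqref{eq:pure} with $p>3$. We do not decide whether solutions are nevertheless global in that range. Nor do we place the high frequencies in $L^p$ with $p>3$, as several of the papers just mentioned do.

The main difficulty is that sound can focus, so the bound $|u|\lesssim\eps t^{-1/2}$ of the incompressible theory is not available. What replaces it is the fact that focusing is brief. The energy that can reach a given point by time $T$ is $O(\eps^2T)$, and sound crosses a ball of radius $r$ in time $O(r)$. This explains \eqref{eq:carleson} for the acoustic part, and \eqref{eq:carleson} controls the forcing that sound exerts on the solenoidal part. A second difficulty is that $L^3$ sits exactly at the level of the $L^2_tL^\infty_x$ Strichartz estimate, which is false in three dimensions \cite{KM}. We use $L^{12/5}_tL^{12}_x$ instead. This loses derivatives, which we recover from an energy estimate of sixth order. The use of Strichartz estimates for sound comes from the study of the low Mach number limit \cite{DG,D02}.

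The paper has the following plan. Section \ref{sec:prelim} fixes notation and collects linear estimates, and Section \ref{sec:energy} contains energy estimates localised at the scale travelled by sound. In Section \ref{sec:low} we obtain global bounds for smooth solutions driven by an exponentially decaying force, and deduce Theorem \ref{thm:morrey}. In Section \ref{sec:high} we prove Theorem \ref{thm:main} by writing a rough solution as such a smooth solution plus an exponentially small remainder. The counter-example for $p>3$ is in Section \ref{sec:counter}.

\section{Definitions and Preliminaries}\label{sec:prelim}

Constants $c,C>0$, and those implicit in $\lesssim$ and $\approx$, may depend on $\mu$, $\nu$, $P$ and the number $\gamma$ introduced below. Cubes have sides parallel to the axes. We write $\|f\|_{H^k_r}$ for the supremum of $\|f\|_{H^k(Q)}$ over cubes of side $r$, and $L^2_r=H^0_r$. The Helmholtz projections are $\QQ=\nabla\Delta^{-1}\dv$ and $\PP=I-\QQ$.

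We consider the equations with a force $h$,
\begin{equation}\label{eq:forced}
\partial_t(a,u)=\cN(a,u)+h,
\end{equation}
where, with $k_1(a)=P'(1+a)/(1+a)-1$ and $k_2(a)=-a/(1+a)$,
\[
\cN(a,u)=\big(-\dv((1+a)u),\ -u\cdot\nabla u-(1+k_1(a))\nabla a+(1+k_2(a))\cA u\big).
\]
The linear part of $\cN$ is $L(a,u)=(-\dv u,-\nabla a+\cA u)$. Two other forms of \eqref{eq:forced} will be needed. With $\sigma=\int_1^\rho\sqrt{P'(s)}\,s^{-1}\dd s$, $U=(\sigma,u)$ and $\beta=k_2(a)$, it takes the symmetric form
\begin{equation}\label{eq:sym}
\partial_tU+\sum_{\ell=1}^3S_\ell(U)\partial_\ell U=\big(0,(1+\beta)\cA u\big)+\fh,
\quad
S_\ell(U)=\begin{pmatrix}u_\ell&\sqrt{P'(\rho)}\,e_\ell^{\mathsf T}\\ \sqrt{P'(\rho)}\,e_\ell&u_\ell I\end{pmatrix}.
\end{equation}
With $m=\rho u$, it takes the conservative form
\begin{equation}\label{eq:cons}
\partial_ta+\dv m=G_1,\qquad \partial_tm+\nabla a=\cA u-\dv F_1+G_2,\qquad u=m-F_2,
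\end{equation}
where $F_1=\rho u\otimes u+(P(\rho)-P(1)-a)I$ and $F_2=au$. Near the origin, each of $U$, $(a,u)$ and $(a,m)$ is a smooth function of any other, vanishing at $0$. Both $\fh$ and $G=(G_1,G_2)$ have the form $\Psi(U)h$ with $\Psi$ smooth. Both $F_1$ and $F_2$ have the form $\sum_iU_i\Phi_i(U)$ with $\Phi_i$ smooth and $\Phi_i(0)=0$.

By a \emph{smooth solution} we mean one which is $C^1$ in time with values in $H^\infty=\bigcap_kH^k$ and has $\inf\rho>0$. We rely on two local existence theorems.
\begin{enumerate}
\item[(L1)] For data in $H^\infty$ with $\inf\rho_0>0$, and $h$ continuous in time with values in $H^\infty$, \eqref{eq:forced} has a unique local smooth solution. It continues as long as its $H^7$ norm and $\sup(1/\rho)$ stay bounded. This is classical \cite{MN,Kaw}, and the proof is unaffected if the bounded linear term $-\chi(D)(a,u)$ is added to the right-hand side.
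\item[(L2)] If $a_0\in\dot B^1_{3,1}$, $\inf\rho_0>0$ and $u_0\in\dot B^0_{3,1}$, then on some interval $[0,T]$ the system \eqref{eq:cns} has a unique solution with $\inf\rho>0$, $a\in C_t\dot B^1_{3,1}$, $u\in C_t\dot B^0_{3,1}$ and $\partial_tu,\nabla^2u\in L^1_t\dot B^0_{3,1}$. This is due to Danchin \cite{D14}.
\end{enumerate}

The next lemma lists the Gagliardo--Nirenberg and Moser inequalities (see \cite[Chapter 13]{T}). Uniformity in $Q$ follows by dividing $Q$ into cubes of side between $1$ and $2$ and using H\"older's inequality for sums.

\begin{lem}\label{lem:calc}
Let all norms be taken on a cube $Q$ of side at least one, and let $1<p,p_0,p_1\leq\infty$. The following hold with constants independent of $Q$.
\begin{enumerate}
\item[(i)] If $k=(1-\theta)k_0+\theta k_1$ for integers $k_0<k<k_1$, and $1/p=(1-\theta)/p_0+\theta/p_1$, then $\|f\|_{W^{k,p}}\lesssim\|f\|_{W^{k_0,p_0}}^{1-\theta}\|f\|_{W^{k_1,p_1}}^{\theta}$.
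\item[(ii)] If $i+j\leq k$ and $1/p=1/p_0+1/p_1$, then
\[
\big\||\nabla^if||\nabla^jg|\big\|_{L^p}\lesssim\|f\|_{L^{p_0}}\|g\|_{W^{k,p_1}}+\|f\|_{W^{k,p_1}}\|g\|_{L^{p_0}}.
\]
\item[(iii)] If $\Phi$ is smooth on a closed ball centred at $0$ which contains the range of $f$, and $\Phi(0)=0$, then $\|\Phi(f)\|_{W^{k,p}}\lesssim\|f\|_{W^{k,p}}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:proj}
Let $f\in H^\infty$, let $Q$ have side $r\geq1$ and let $k\geq0$. Then
\begin{align}
\|\QQ\dv f\|_{H^k(Q)}&\lesssim\sum_{n\in\Z^3}\langle n\rangle^{-4}\|f\|_{H^{k+1}(Q+rn)},\label{eq:proj1}\\
\|\QQ f\|_{H^k_r}+\|\PP f\|_{H^k_r}&\lesssim\|f\|_{H^k_r}+\sup_{s\geq r}\,(r/s)^{1/2}\|f\|_{L^2_s}.\label{eq:proj2}
\end{align}
In particular $\|\PP f\|_{\cM}\lesssim\|f\|_{\cM}$.
\end{lem}

\begin{proof}
Split $f$ with a smooth cut-off equal to one on $2Q$ and supported in $3Q$. The near part is handled by the boundedness of $\QQ$ on Sobolev spaces. For the far part, the derivatives of order $j$ of the kernel of $\QQ$ are $O(|x|^{-3-j})$. When $j\geq1$ this gives a sum with weights $\langle n\rangle^{-4}$, which proves \eqref{eq:proj1} and bounds the derivatives in \eqref{eq:proj2}. When $j=0$, the Cauchy--Schwarz inequality on dyadic shells bounds the far part in $L^2(Q)$ by $C\sum_{i\geq0}2^{-3i/2}\|f\|_{L^2_{2^ir}}$.
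\end{proof}

For a scalar $a$ and a vector field $w$ put $\mathcal B(a,w)=(\dv w,\nabla a)$ and
\[
\cC(t)=\cos(t|D|)-\frac{\sin(t|D|)}{|D|}\,\mathcal B.
\]
On pairs with $w=\QQ w$ we have $\mathcal B^2=\Delta$, so there $\cC(t)=e^{-t\mathcal B}$ is the acoustic group.

\begin{lem}\label{lem:wave}
Let $Q$ have side $R\geq1$ and let $Q'\subset Q$ be a cube of side $r$. Then
\begin{align}
\|\cC(Rt)f\|_{L^{12/5}(0,1;W^{1,12}(Q))}&\lesssim R^{-5/12}\|f\|_{H^2(5Q)},\label{eq:str}\\
\|\cC(Rt)f\|_{L^2(0,1;H^k(Q'))}&\lesssim(r/R)^{1/2}\|f\|_{H^k(5Q)}.\label{eq:led}
\end{align}
\end{lem}

\begin{proof}
We have $\cC(t)=\sum_\pm e^{\pm it|D|}M_\pm$ with Fourier multipliers $M_\pm$ bounded on $L^2$. By Huygens' principle the kernel of $\cC(t)$ is supported on $|x|=|t|$. For \eqref{eq:str}, multiply $f$ by a cut-off equal to one on $4Q$ and supported in $5Q$, and apply the Strichartz estimate (see \cite{GV})
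\[
\|e^{\pm it|D|}g\|_{L^{12/5}(\R;L^{12}(\R^3))}\lesssim\|g\|_{\dot H^{5/6}}.
\]
For \eqref{eq:led} we may take $k=0$. If $x'$ is the centre of $Q'$, then
\[
\|\cC(Rt)f\|_{L^2(Q')}^2\lesssim\int_{||y-x'|-Rt|<r}|f(y)|^2\dd y.
\]
For $0\leq t\leq1$ these shells lie in $5Q$, and each $y$ belongs to them for a set of times of measure at most $2r/R$. Integrate in $t$.
\end{proof}

\section{Localised energy estimates}\label{sec:energy}

Fix $\gamma>0$. In this section $(a,u)$ is a smooth solution of \eqref{eq:forced} on $[0,T_1]$ such that, on this interval,
\begin{gather}
\|(a,u)(0)\|_{\cM^7}\leq\eps,\qquad\|h(t)\|_{W^{9,3}}\leq\eps e^{-\gamma t},\label{eq:data}\\
\|U(t)\|_{W^{1,\infty}}\leq\delta:=\eps^{3/4},\label{eq:boot1}
\end{gather}
and $\eps$ is small. Note that $W^{9,3}$ embeds in both $W^{7,\infty}$ and $\cM^7$.

Given $T\geq1$ and $x_0\in\R^3$, let $\omega(x)=\exp(-\langle(x-x_0)/T\rangle)$, so that $|\nabla\omega|\leq\omega/T$. We write $\|\cdot\|_\omega$ for the norm of $L^2(\omega\dd x)$, $H^k(\omega)$ for the corresponding Sobolev space, and
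\[
[f]_k^2=\sum_{i\leq k}T^{i-k}\|\nabla^if\|_\omega^2.
\]
Let $\eta=\frac12\rho|u|^2+\rho\int_1^\rho(P(s)-P(1))s^{-2}\dd s\approx|U|^2$ be the energy density. For $0\leq j\leq6$ and a small constant $\kappa>0$ set
\begin{align*}
\cE_j&=\|\nabla^jU\|_\omega^2+\|\nabla^{j+1}U\|_\omega^2+\kappa\int\omega\,\nabla^ju\cdot\nabla^j\nabla\sigma\dd x,\\
\cD_j&=\|\nabla^{j+1}U\|_\omega^2+\|\nabla^{j+2}u\|_\omega^2,
\end{align*}
except that in $\cE_0$ the first term is replaced by $\int\omega\eta\dd x$. Thus $\cE_j\approx\|\nabla^jU\|_\omega^2+\|\nabla^{j+1}U\|_\omega^2$. These are weighted versions of the functionals in \cite{MN,Kaw,GW}. Finally let $\cF=\|\fh\|_{H^7(\omega)}$, $\cK_0=0$ and
\[
\cK_j=\sum_{\ell=1}^3\sum_{i=1}^j\int\omega\,|\nabla^i(S_\ell(U))|\,|\nabla^{j+1-i}U|\,|\nabla^jU|\dd x.
\]

\begin{lem}\label{lem:diff}
For $0\leq j\leq6$ we have $\cK_j\lesssim\delta[U]_j^2$ and
\begin{equation}\label{eq:diff}
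\frac{\mathrm d}{\mathrm dt}\cE_j+c\cD_j\leq C\Big(T^{-1}\big(\cE_j+[U]_j^2\big)+\cK_j+\cF\cE_j^{1/2}\Big).
\end{equation}
\end{lem}

\begin{proof}
Rescale Lemma \ref{lem:calc} to cubes of side $\sqrt T$, on which $\omega$ is essentially constant, and sum. This gives $[\Phi(U)]_k\lesssim[U]_k$ when $\Phi(0)=0$, and
\[
\big\||\nabla^if||\nabla^{k-i}g|\big\|_\omega\lesssim\|f\|_{L^\infty}[g]_k+[f]_k\|g\|_{L^\infty}.
\]
We apply this to functions of $U$, or to their gradients when both factors are differentiated, and obtain from \eqref{eq:boot1}
\begin{equation}\label{eq:nonlin}
\begin{gathered}
\cK_i\lesssim\delta[U]_i^2,\qquad
\|\nabla^j((S_\ell(U)-S_\ell(0))\partial_\ell U)\|_\omega\lesssim\delta[U]_{j+1},\\
\|\nabla^{j-1}(\beta\cA u)\|_\omega\lesssim\delta[U]_{j+1}\quad(j\geq1),\\
\|\nabla^j(\beta\cA u)\|_\omega\lesssim\delta\|\nabla^{j+2}u\|_\omega+\delta[U]_{j+1}.
\end{gathered}
\end{equation}
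The coercivity of $-\cA$, applied to $\omega^{1/2}f$, gives
\[
-\int\omega f\cdot\cA f\dd x\geq c\|\nabla f\|_\omega^2-CT^{-2}\|f\|_\omega^2.
\]
For $1\leq i\leq7$, apply $\nabla^i$ to \eqref{eq:sym} and pair with $\omega\nabla^iU$. Integrate by parts in the principal transport term, using the symmetry of $S_\ell$, and once in the term containing $\beta\cA u$. The result is
\begin{multline}\label{eq:leveli}
\frac{\mathrm d}{\mathrm dt}\|\nabla^iU\|_\omega^2+c\|\nabla^{i+1}u\|_\omega^2\\
\leq C\big(T^{-1}\|\nabla^iU\|_\omega^2+\cK_i+\|\nabla^{i-1}(\beta\cA u)\|_\omega^2+\cF\|\nabla^iU\|_\omega\big).
\end{multline}
For $i=0$ we use instead the identity
\[
\partial_t\eta+\dv\big((\eta+P(\rho)-P(1))u\big)=u\cdot\cA u+\nabla_U\eta\cdot\fh.
\]
It gives \eqref{eq:leveli} with $\int\omega\eta\dd x$ on the left and without the two middle terms on the right.

For the cross term, write \eqref{eq:sym} as $\partial_tU=LU+\fh+{}$nonlinear terms, and integrate by parts in the term containing $\partial_t\sigma$. By \eqref{eq:nonlin},
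\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\int\omega\,\nabla^ju\cdot\nabla^j\nabla\sigma\dd x+\tfrac12\|\nabla^{j+1}\sigma\|_\omega^2\\
\leq C\big(\|\nabla^{j+1}u\|_\omega^2+\|\nabla^{j+2}u\|_\omega^2+T^{-1}\cE_j+\delta[U]_{j+1}^2+\cF\cE_j^{1/2}\big).
\end{multline*}
Add $\kappa$ times this to \eqref{eq:leveli} for $i=j$ and $i=j+1$. Since $[U]_{j+1}^2\leq\cD_j+T^{-1}[U]_j^2$, we obtain \eqref{eq:diff} once $\kappa$, and then $\delta$, are small.
\end{proof}

\begin{lem}\label{lem:energy}
For $0\leq t\leq\min(T,T_1)$,
\begin{gather}
\|U(t)\|_{H^7(\omega)}\lesssim\|U(0)\|_{H^7(\omega)}+\int_0^t\|h\|_{H^7(\omega)}\dd s\lesssim\eps T^{1/2},\label{eq:energy}\\
\|\fh(t)\|_{H^7(\omega)}+\|G(t)\|_{H^7(\omega)}\lesssim\eps T^{1/2}e^{-\gamma t}.\label{eq:force}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{lem:calc}\,(iii) on unit cubes gives
\[
\|\Psi(U)h\|_{H^7(\omega)}\lesssim\|h\|_{H^7(\omega)}+e^{-\gamma t}\|U\|_{H^7(\omega)}.
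\]
Sum \eqref{eq:diff} over $j$. For $j\geq1$ we have $\cK_j\lesssim\delta\cD_{j-1}+T^{-1}[U]_{j-1}^2$, and the first of these terms is absorbed. Hence $\cE=\sum_j\cE_j\approx\|U\|_{H^7(\omega)}^2$ satisfies
\[
\cE'\leq C(T^{-1}+e^{-\gamma t})\cE+C\|h\|_{H^7(\omega)}\cE^{1/2}.
\]
Both claims follow from Gr\"onwall's lemma and $\|f\|_{H^7(\omega)}\lesssim T^{1/2}\|f\|_{\cM^7}$.
\end{proof}

Letting $T\to\infty$ in the first inequality of \eqref{eq:energy}, we also have
\begin{equation}\label{eq:H7}
\|U(t)\|_{H^7}\lesssim\|U(0)\|_{H^7}+\int_0^t\|h\|_{H^7}\dd s.
\end{equation}

\section{Low frequency analysis}\label{sec:low}

The core of the paper is the following a priori estimate.

\begin{prop}\label{prop:apriori}
Let $(a,u)$ be a smooth solution of \eqref{eq:forced} on $[0,T_*]$ which satisfies \eqref{eq:data}. If $\eps$ is small enough, then \eqref{eq:decay4} and \eqref{eq:boot1} hold for $t\leq T_*$, and \eqref{eq:carleson} holds for $1\leq T\leq T_*$. The smallness condition and the constants do not depend on $T_*$.
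\end{prop}

\subsection{Rescaling and the bootstrap assumptions}

For $T\geq1$ put $R=\sqrt T$ and
\[
U^R(t,x)=R\,U(R^2t,Rx).
\]
We rescale $a$, $u$ and $m$ in the same way, $F_1$ and $F_2$ with the factor $R^2$, and $G$ with the factor $R^3$. In the new variables the speed of sound is $R$. Let $J=[1/2,1]$, let $Q^r$ run over the cubes of side $r$, and define
\begin{align*}
X(T)&=R^{-1/2}\sup_{Q^R}\big(\|U^R\|_{L^\infty(J;H^6(Q^R))}+\|U^R\|_{L^2(J;H^7(Q^R))}\big),\\
Y(T)&=R^{-1/12}\sup_{Q^R}\|U^R\|_{L^{12/5}(J;W^{1,12}(Q^R))},\\
Z(T)&=\sup_{Q^1}\|U^R\|_{L^2(J;H^4(Q^1))}+\sup_{r\geq1}\sup_{Q^r}r^{-1/2}\|U^R\|_{L^2(J\times Q^r)}.
\end{align*}
For a smooth solution these are continuous functions of $T$. Suppose that \eqref{eq:boot1} holds on $[0,T_1]\subset[0,T_*]$ and that
\begin{equation}\label{eq:boot2}
X(T)+Y(T)+Z(T)\leq\delta\qquad\text{for }1\leq T\leq T_1.
\end{equation}
We shall prove that
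\begin{equation}\label{eq:goal}
X(T)+Y(T)+Z(T)\lesssim\eps\qquad\text{for }1\leq T\leq T_1.
\end{equation}
Recall that $\delta=\eps^{3/4}$, so $\delta^2\leq\eps$ and $\delta^3\leq\eps^2$.

Let $T_0\geq4$ be a constant, to be fixed in Section \ref{sub:smooth}. For $T\leq T_0$, \eqref{eq:goal} follows from \eqref{eq:energy} and Sobolev embedding. We therefore fix $T\in[T_0,T_1]$. Since \eqref{eq:boot2} also holds at $T/2$, the norms defining $X(T)$, $Y(T)$ and $Z(T)$ remain $O(\delta)$ when $J$ is replaced by $J'=[1/4,1]$. We record three further facts. Estimate \eqref{eq:energy}, with $Rr$ in place of $T$, gives
\begin{equation}\label{eq:large}
\|U^R(t)\|_{L^2_r}\lesssim\eps r^{1/2}\qquad(0\leq t\leq1,\ r\geq R).
\end{equation}
From $\|Rf(R\,\cdot)\|_{\cM}\leq\|f\|_{\cM}$, the bound $|G|\lesssim|h|$ and \eqref{eq:force} we get
\begin{equation}\label{eq:G}
\|m^R(0)\|_{\cM}+\int_0^1\|G^R\|_{\cM}\dd t+\sup_{t\in J'}\|G^R(t)\|_{H^4_R}\lesssim\eps.
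\end{equation}
Lastly, if $T'\geq1$ and $r\geq\sqrt{T'}$, then $\int_{T'/2}^{T'}\int_{Q^r}|U|^2\leq Z(T')^2T'r$. Summing over $T'=2^{-i}T\geq1$, and using \eqref{eq:energy} for $t\leq1$, we find
\begin{equation}\label{eq:sumZ}
\int_0^T\!\!\int_{Q^r}|U|^2\dd x\dd t\lesssim\Big(\eps+\sup_{1\leq T'\leq T}Z(T')\Big)^2Tr\qquad(r\geq\sqrt T).
\end{equation}
This last estimate holds for every $T\in[1,T_1]$.

\subsection{The estimate of the higher derivatives}\label{sub:smooth}

We first bound $\cK_6$. Let $Q$ have side $R$. By Lemma \ref{lem:calc}\,(i), on $Q$,
\begin{equation}\label{eq:GN}
\|f\|_{W^{5,12/5}}\lesssim\|f\|_{W^{1,12}}^{1/5}\|f\|_{H^6}^{4/5},\qquad
\|f\|_{W^{6,24/11}}^2\lesssim\|f\|_{W^{5,12/5}}\|f\|_{H^7}.
\end{equation}
The matrix $S^R=R(S_\ell(U^R/R)-S_\ell(0))$ is bounded by $U^R$ in every Sobolev norm on $Q$, by Lemma \ref{lem:calc}\,(iii). Apply part (ii) of that lemma to $\nabla S^R$ and $\nabla U^R$, with $k=5$, $p_0=12$ and $p_1=24/11$. For $1\leq i\leq6$ it gives
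\begin{align*}
\int_Q|\nabla^iS^R||\nabla^{7-i}U^R||\nabla^6U^R|\dd x
&\lesssim\|U^R\|_{W^{1,12}}\|U^R\|_{W^{6,24/11}}^2\\
&\lesssim\|U^R\|_{W^{1,12}}^{6/5}\|U^R\|_{H^6}^{4/5}\|U^R\|_{H^7}.
\end{align*}
The three factors lie in $L^2(J')$, $L^\infty(J')$ and $L^2(J')$ respectively. So the integral over $J'$ is at most
\[
C(\delta R^{1/12})^{6/5}(\delta R^{1/2})^{4/5}(\delta R^{1/2})=C\delta^3R.
\]
Returning to the original variables multiplies this space-time integral by $R^{-11}$ and turns $Q$ into a cube of side $T$. Summing over a grid of such cubes against $\omega$, we obtain
\begin{equation}\label{eq:K6}
\int_{T/4}^T\cK_6\dd t\lesssim\delta^3T^{-5}\leq\eps^2T^{-5}.
\end{equation}

For $T/4\leq t\leq T$ let $\tau=t-T/4+T_0$, so that $T_0\leq\tau\leq2T$. By \eqref{eq:diff},
\[
\frac{\mathrm d}{\mathrm dt}(\tau^7\cE_6)+c\tau^7\cD_6
\leq C\Big(\tau^6\|\nabla^7U\|_\omega^2+\sum_{i\leq6}\tau^i\|\nabla^iU\|_\omega^2+T^7\cK_6+T^7\cF\cE_6^{1/2}\Big).
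\]
We fix $T_0$ so large that the first term on the right is absorbed. Interpolation on cubes of side $\sqrt\tau$ bounds the sum by $\theta\tau^7\cD_6+C_\theta\|U\|_\omega^2$ for any $\theta>0$. Now integrate from $T/4$, where $\tau=T_0$, and use Lemma \ref{lem:energy} and \eqref{eq:K6}. This yields
\[
T^7\sup_{T/2\leq t\leq T}\|\nabla^6U\|_\omega^2+T^7\int_{T/2}^T\|\nabla^7U\|_\omega^2\dd t\lesssim\eps^2T^2.
\]
Since $x_0$ is arbitrary, this says that $\nabla^6U^R$ and $\nabla^7U^R$ have norm $O(\eps R^{1/2})$ in $L^\infty(J;L^2(Q))$ and $L^2(J\times Q)$ respectively. Interpolating with \eqref{eq:large}, we conclude that
\begin{equation}\label{eq:X}
X(T)\lesssim\eps.
\end{equation}

\subsection{The estimate of the acoustic part}

In this subsection and the next, all functions are rescaled and we drop the superscript $R$. Put $W=(a,\QQ m)$ and $\Theta=\mu\nabla u+(\nu-\mu)(\dv u)I-F_1$. By \eqref{eq:cons}, for $t\in J$,
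\begin{equation}\label{eq:duh}
W(t)=\cC\big(R(t-\tfrac12)\big)W(\tfrac12)+\int_{1/2}^t\cC(R(t-s))\big(G_1,\QQ\dv\Theta+\QQ G_2\big)(s)\dd s.
\end{equation}
Let $Q$ have side $R$. Since $F_1=\sum_iU_i\,R\Phi_i(U/R)$, Lemma \ref{lem:calc} and \eqref{eq:GN} give, on $Q$,
\[
\|F_1\|_{H^5}\lesssim\|U\|_{L^{12}}\|U\|_{W^{5,12/5}}\lesssim\|U\|_{W^{1,12}}^{6/5}\|U\|_{H^6}^{4/5}.
\]
The norm of the right-hand side in $L^2(J)$ is $O(\delta^2R^{1/2})$. Together with \eqref{eq:X} this gives $\|\Theta\|_{L^1(J;H^5(Q))}\lesssim\eps R^{1/2}$, uniformly in $Q$. By Lemma \ref{lem:proj}, \eqref{eq:large}, \eqref{eq:G} and \eqref{eq:X}, it follows that
\[
\|W(\tfrac12)\|_{H^4(5Q)}+\big\|(G_1,\QQ\dv\Theta+\QQ G_2)\big\|_{L^1(J;H^4(5Q))}\lesssim\eps R^{1/2}.
\]
Applying Lemma \ref{lem:wave} and Minkowski's inequality to \eqref{eq:duh}, we obtain
\begin{equation}\label{eq:W}
\begin{aligned}
\|W\|_{L^{12/5}(J;W^{1,12}(Q^R))}&\lesssim\eps R^{1/12},\\
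\|W\|_{L^2(J;H^4(Q^r))}&\lesssim\eps r^{1/2}\qquad(1\leq r\leq R).
\end{aligned}
\end{equation}

\subsection{The estimate of the solenoidal part}

The field $v=\PP m$ satisfies
\[
\partial_tv-\mu\Delta v=-\PP\dv F+\PP G_2,\qquad F=F_1+\mu R^{-1}\nabla F_2.
\]
Let $Q_n=n+[0,1]^3$ for $n\in\Z^3$. We claim that
\begin{equation}\label{eq:v}
\begin{aligned}
\|v\|_{L^\infty(J;H^3(Q_n))}+\|v\|_{L^2(J;H^4(Q_n))}&\lesssim\eps,\\
\|v\|_{L^2(J\times Q^r)}&\lesssim\eps r^{1/2}\qquad(r\geq1).
\end{aligned}
\end{equation}
Put $c_n=\|U\|_{L^2([0,1]\times Q_n)}$. By \eqref{eq:sumZ} and \eqref{eq:boot2},
\begin{equation}\label{eq:cn}
\sum_{n\in Q^r}c_n^2\lesssim\delta^2r\qquad(r\geq1),
\end{equation}
and in particular $c_n\lesssim\delta$. By Minkowski's inequality, the sequence $d_n=\sum_{l}\langle n-l\rangle^{-4}c_l$ also satisfies \eqref{eq:cn}. For $t\in J$ write $v=v_0-v_1-v_2$, where
\[
v_0(t)=e^{\mu t\Delta}\PP m(0)+\int_0^te^{\mu(t-s)\Delta}\PP G_2\dd s,
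\]
and $v_1$ and $v_2$ are the integrals of $e^{\mu(t-s)\Delta}\PP\dv F(s)$ over $[0,1/4]$ and $[1/4,t]$. We check \eqref{eq:v} for each term.

The heat semigroup is bounded on $\cM$ and on $H^4_1$, and for times at least $1/4$ it maps $\cM$ to $H^4_1$. Hence $v_0$ satisfies \eqref{eq:v}, by \eqref{eq:G} and \eqref{eq:proj2}.

For the other terms we use the classical bound $C(\sqrt s+|x|)^{-3-j}$ for the kernel of $\nabla^je^{\mu s\Delta}\PP$ (see \cite{KT}). In $v_1$ we move all derivatives onto the kernel. Since $|F_1|+|F_2|\lesssim|U|^2$,
\[
\|v_1\|_{L^\infty(J;H^4(Q_n))}\lesssim\sum_l\langle n-l\rangle^{-4}c_l^2\lesssim\delta d_n.
\]
As $\delta^2\leq\eps$, this gives \eqref{eq:v} for $v_1$.

In $v_2$ we decompose $F$ with a smooth partition of unity at the unit scale. For the pieces far from $Q_n$ we use the kernel bound. For those near $Q_n$ we use Minkowski's inequality, the boundedness of the heat semigroup on $L^2$, and $\|\nabla e^{\mu t\Delta}f\|_{L^2(\R_+\times\R^3)}\lesssim\|f\|_{L^2}$. This gives
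\begin{align*}
\|v_2\|_{L^\infty(J;H^3(Q_n))}+\|v_2\|_{L^2(J;H^4(Q_n))}&\lesssim\sup_l\|F\|_{L^1(J';H^4(Q_l))},\\
\|v_2\|_{L^2(J\times Q_n)}&\lesssim\sum_l\langle n-l\rangle^{-4}\|F\|_{L^1(J';L^2(Q_l))}.
\end{align*}
The spaces $H^4(Q_l)$ and $H^5(Q_l)$ are algebras, so the bounds on $Z$ and $X$ imply
\[
\|F\|_{L^1(J';H^4(Q_l))}\lesssim\|U\|_{L^2(J';H^4(Q_l))}^2+R^{-1}\|U\|_{L^2(J';H^5(Q_l))}^2\lesssim\delta^2.
\]
Moreover $|F|\lesssim|U|(|U|+|\nabla U|)$, so
\[
\|F\|_{L^1(J';L^2(Q_l))}\lesssim c_l\|U\|_{L^2(J';W^{1,\infty}(Q_l))}\lesssim\delta c_l.
\]
Thus $\|v_2\|_{L^2(J\times Q_n)}\lesssim\delta d_n$, and \eqref{eq:v} is proved.

By \eqref{eq:v} and Sobolev embedding, $\|v(t)\|_{W^{1,\infty}}\lesssim\eps$ for $t\in J$. By \eqref{eq:proj2}, \eqref{eq:large} and \eqref{eq:X}, $\|v(t)\|_{H^1_R}\lesssim\eps R^{1/2}$. H\"older's inequality then gives
\begin{equation}\label{eq:v12}
\|v\|_{L^\infty(J;W^{1,12}(Q^R))}\lesssim\eps^{5/6}(\eps R^{1/2})^{1/6}=\eps R^{1/12}.
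\end{equation}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By Lemma \ref{lem:calc}\,(iii), the Sobolev norms of $U^R$ on a cube are controlled by those of $(a^R,m^R)=W+(0,v)$. So \eqref{eq:W} and \eqref{eq:v12} give $Y(T)\lesssim\eps$. Likewise \eqref{eq:W} and \eqref{eq:v}, together with \eqref{eq:large} for $r\geq R$, give $Z(T)\lesssim\eps$. With \eqref{eq:X} this proves \eqref{eq:goal}.

For $1\leq T\leq T_1$, Sobolev embedding gives
\[
\|U(T)\|_{W^{4,\infty}}\leq R^{-1}\|U^R(1)\|_{W^{4,\infty}}\lesssim R^{-1/2}X(T)\lesssim\eps T^{-1/4},
\]
and for times up to $1$ the same norm is $O(\eps)$ by \eqref{eq:energy}. For small $\eps$, both \eqref{eq:boot1} and \eqref{eq:boot2} therefore hold with $\delta/2$ in place of $\delta$. Note that \eqref{eq:goal} at $T=1$ required only \eqref{eq:boot1}. By continuity we may take $T_1=T_*$. Finally, \eqref{eq:carleson} follows from \eqref{eq:sumZ} and \eqref{eq:goal}.
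\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morrey}]
Cutting off and mollifying, we approximate the data by functions in $C_c^\infty$ with $\cM^7$ norm $O(\eps)$. By (L1), Proposition \ref{prop:apriori} with $h=0$, and \eqref{eq:H7}, the corresponding smooth solutions are global. They satisfy \eqref{eq:carleson} and \eqref{eq:decay4} uniformly, and their time derivatives are bounded in $W^{2,\infty}$. By the Arzel\`a--Ascoli theorem a subsequence converges locally uniformly, with three spatial derivatives, to a solution with the same bounds.

For uniqueness, the difference $(b,z)=(\rho_1-\rho_2,u_1-u_2)$ of two solutions satisfies
\begin{align*}
\partial_tb+u_1\cdot\nabla b&=O(|b|+|z|+|\nabla z|),\\
\rho_1(\partial_tz+u_1\cdot\nabla z)-\cA z+\nabla\big(P(\rho_1)-P(\rho_2)\big)&=O(|b|+|z|).
\end{align*}
Pair these with $e^{-\langle x\rangle}b$ and $e^{-\langle x\rangle}z$, and integrate by parts. The terms containing $\nabla z$ are absorbed by the viscosity, and Gr\"onwall's lemma gives $(b,z)=0$.
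\end{proof}

\section{High frequency analysis}\label{sec:high}

We now prove Theorem \ref{thm:main}, and abbreviate $B^s=B^s_{3,1}$. The density is never smoothed by the flow, so we cannot wait until Theorem \ref{thm:morrey} applies. Instead, to a solution $(a,u)$ of \eqref{eq:cns} we associate the solution of
\begin{equation}\label{eq:nudge}
\partial_t(\bar a,\bar u)=\cN(\bar a,\bar u)+\chi(D)(a-\bar a,u-\bar u),\qquad(\bar a,\bar u)(0)=0.
\end{equation}
This device is borrowed from data assimilation \cite{AOT}. The solution $(\bar a,\bar u)$ is smooth, and we shall see that the difference $V=(b,z)=(a-\bar a,u-\bar u)$ decays exponentially. It satisfies
\begin{equation}\label{eq:V}
\partial_tV-LV+\chi(D)V=(f-u\cdot\nabla b,\ g),
\end{equation}
where
\begin{align*}
f={}&-z\cdot\nabla\bar a-a\dv z-b\dv\bar u,\\
g={}&-u\cdot\nabla z-z\cdot\nabla\bar u-k_1(a)\nabla b-(k_1(a)-k_1(\bar a))\nabla\bar a\\
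&+k_2(a)\cA z+(k_2(a)-k_2(\bar a))\cA\bar u.
\end{align*}

\subsection{Decay of the rough part}

We use the following facts from \cite[Chapter 2]{BCD}. The space $B^1$ embeds in $W^{1,3}$, $B^{1/2}_{6,1}$ and $B^0_{\infty,1}$. Multiplication by a function in $B^1$ or in $W^{2,\infty}$ is bounded on $B^0$ and on $B^1$. Finally,
\begin{equation}\label{eq:comm}
\sum_{j\geq0}2^j\|[u\cdot\nabla,\Delta_j]b\|_{L^3}\lesssim\|\nabla u\|_{B^0_{\infty,1}}\|b\|_{B^1}.
\end{equation}
We also need that, for $\Phi$ smooth near $0$ and $\|\bar a\|_{W^{2,\infty}}+\|b\|_{B^1}$ small,
\begin{equation}\label{eq:comp}
\|\Phi(\bar a+b)-\Phi(\bar a)\|_{B^1}\lesssim\|b\|_{B^1}.
\end{equation}
To see this, put $D_yb=b(\cdot+y)-b$ and $D^2_y=D_y+D_{-y}$, and recall that
\[
\|b\|_{B^1}\approx\|b\|_{L^3}+\int_{|y|\leq1}\|D_y^2b\|_{L^3}\frac{\mathrm dy}{|y|^4}.
\]
The function $\Phi(s+b)-\Phi(s)$ and its derivatives in $s$ are $O(|b|)$. Taylor's formula therefore bounds $\|D^2_y(\Phi(\bar a+b)-\Phi(\bar a))\|_{L^3}$ by a multiple of
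\[
\|D^2_yb\|_{L^3}+\|D_yb\|_{L^6}^2+|y|^2\|b\|_{W^{1,3}}.
\]
The middle term contributes at most $C\|b\|_{B^{1/2}_{6,1}}^2$ to the integral, and \eqref{eq:comp} follows.

\begin{lem}\label{lem:rough}
There are $\gamma,\delta_0>0$, depending only on $\mu$, $\nu$ and $P$, with the following property. Let $V$ solve \eqref{eq:V} on $[0,t_1]$ and put
\[
\cV(t_1)=\sup_{t\leq t_1}e^{\gamma t}\big(\|b\|_{B^1}+\|z\|_{B^0}\big)+\int_0^{t_1}e^{\gamma t}\big(\|b\|_{B^1}+\|z\|_{B^2}\big)\dd t.
\]
If $\cV(t_1)\leq\delta_0$ and $\|(\bar a,\bar u)\|_{W^{4,\infty}}\leq\delta_0$ on $[0,t_1]$, then
\[
\cV(t_1)+\sum_{j\geq0}\sup_{t\leq t_1}\big(2^j\|\Delta_jb\|_{L^3}+\|\Delta_jz\|_{L^3}\big)\lesssim\|b(0)\|_{B^1}+\|z(0)\|_{B^0}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:comp}, multiplication by $a$, $k_1(a)$ or $k_2(a)$ has norm $O(\delta_0)$ on $B^0$ and $B^1$. Also $\|z\cdot\nabla z\|_{B^0}\lesssim\|z\|_{B^0}\|z\|_{B^2}$. Writing $u=\bar u+z$, we obtain at each time
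\begin{equation}\label{eq:source}
\|f\|_{B^1}+\|g\|_{B^0}+\|u\cdot\nabla b\|_{B^0}+\|\nabla u\|_{B^0_{\infty,1}}\|b\|_{B^1}\lesssim\delta_0\big(\|b\|_{B^1}+\|z\|_{B^2}\big).
\end{equation}
Write $b_j=\Delta_jb$, and similarly for the other functions. Let $|\phi|_q$ denote the norm of $e^{\gamma t}\phi$ in $L^q(0,t_1;L^3)$, where $\gamma\leq\min(1,1/(2\nu))$. Put
\begin{align*}
\cV_j={}&2^j|b_j|_\infty+|z_j|_\infty+2^j|b_j|_1+4^j|z_j|_1,\\
I_j={}&2^j\|b_j(0)\|_{L^3}+\|z_j(0)\|_{L^3}+2^j|f_j|_1+|g_j|_1+|\Delta_j(u\cdot\nabla b)|_1\\
&+2^j|[u\cdot\nabla,\Delta_j]b|_1+2^j|b_j\dv u|_1.
\end{align*}
By \eqref{eq:comm} and \eqref{eq:source}, $\sum_jI_j\lesssim\|b(0)\|_{B^1}+\|z(0)\|_{B^0}+\delta_0\cV(t_1)$. Since $\cV(t_1)\leq\sum_j\cV_j$, it suffices to prove that $\cV_j\lesssim I_j$ uniformly in $j$.

For $j\geq2$ we have $\chi(D)\Delta_j=0$, and we use the effective velocity of Haspot \cite{Ha},
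\[
w_j=\QQ z_j-\nu^{-1}\nabla\Delta^{-1}b_j.
\]
Equation \eqref{eq:V} becomes
\begin{align*}
\partial_t\PP z_j-\mu\Delta\PP z_j&=\PP g_j,\\
\partial_tw_j-\nu\Delta w_j&=\QQ g_j+\nu^{-1}\QQ z_j-\nu^{-1}\nabla\Delta^{-1}\Delta_j(f-u\cdot\nabla b),\\
\partial_tb_j+u\cdot\nabla b_j+\nu^{-1}b_j&=f_j-\dv w_j+[u\cdot\nabla,\Delta_j]b.
\end{align*}
At frequency $2^j$ the heat semigroups have norm $O(e^{-c4^jt})$ on $L^3$. Using this in the first two equations, and the $L^3$ energy estimate in the third, we get for large $j$
\begin{align*}
|\PP z_j|_\infty+4^j|\PP z_j|_1&\lesssim I_j,\\
|w_j|_\infty+4^j|w_j|_1&\lesssim I_j+|w_j|_1+2^{-j}|b_j|_1,\\
2^j|b_j|_\infty+2^j|b_j|_1&\lesssim I_j+4^j|w_j|_1.
\end{align*}
Hence $\cV_j\lesssim I_j$ for $j\geq j_1$, where $j_1$ depends only on $\mu$ and $\nu$.

For $j<j_1$ we use the full semigroup. The eigenvalues of the symbol $L(\xi)$ are $-\mu|\xi|^2$ and the roots of $\zeta^2+\nu|\xi|^2\zeta+|\xi|^2$. They have negative real part for $\xi\neq0$ and vanish at $\xi=0$, where $\chi=1$. By compactness we can fix $\gamma$ so small that all eigenvalues of $L(\xi)-\chi(\xi)I$ have real part at most $-3\gamma$ for $|\xi|\leq2^{j_1+1}$. On that ball, $e^{t(L(\xi)-\chi(\xi)I)}$ and each of its $\xi$-derivatives is $O(e^{-2\gamma t})$. So the semigroup has norm $O(e^{-2\gamma t})$ on functions in $L^3$ with spectrum in $|\xi|\leq2^{j_1}$. Duhamel's formula now gives $\cV_j\lesssim I_j$ for $j<j_1$.
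\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Assume first that the data are Schwartz functions. Let $(a,u)$ be the solution given by (L2) on its maximal interval $[0,T^*)$. By the continuity equation $\Delta_0a\in C_tL^3$, so $(a,u)\in C([0,T^*);B^1\times B^0)$. In particular $F_1,F_2\in C_tL^{3/2}$. Now \eqref{eq:cons} reads
\[
\partial_t(a,m)=L(a,m)-(0,\dv F_1+\cA F_2).
\]
Duhamel's formula and Bernstein's inequality show that $\chi(D)(a,m)$, and hence $\chi(D)(a,u)$, belongs to $C([0,T^*);H^\infty)$. By (L1), \eqref{eq:nudge} has a smooth solution on a maximal interval $[0,\bar T)\subset[0,T^*)$.

The hypotheses of Lemma \ref{lem:rough} hold for small $t_1$. Whenever they hold, the lemma gives $\cV(t_1)\lesssim\eps$, so $h=\chi(D)V$ satisfies $\|h(t)\|_{W^{9,3}}\lesssim\eps e^{-\gamma t}$ on $[0,t_1]$. Proposition \ref{prop:apriori} then applies to $(\bar a,\bar u)$ and gives $\|(\bar a,\bar u)\|_{W^{4,\infty}}\lesssim\eps$. If $\eps_0$ is small, both hypotheses are strictly improved. By continuity all these bounds hold on $[0,\bar T)$. Since
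\[
\|h\|_{H^7}\lesssim\|\chi(D)(a,u)\|_{L^2}+\|(\bar a,\bar u)\|_{L^2},
\]
estimate \eqref{eq:H7}, Gr\"onwall's lemma and (L1) show that $\bar T=T^*$.

Next apply the first inequality in \eqref{eq:energy} to $(\bar a,\bar u)$, with $T=1+t$. By Sobolev embedding its left-hand side controls five derivatives at $x_0$. Taking $L^3$ norms in $x_0$ and using Young's inequality, we get
\[
\|(\bar a,\bar u)(t)\|_{W^{5,3}}\lesssim(1+t)^{3/2}\int_0^t\|h\|_{W^{7,3}}\dd s\lesssim\eps(1+t)^{3/2}.
\]
Adding the bounds for $V$, we obtain for $t_1<T^*$
\begin{equation}\label{eq:besov}
\sum_{j\geq0}\sup_{t\leq t_1}\big(2^j\|\Delta_ja\|_{L^3}+\|\Delta_ju\|_{L^3}\big)+\int_0^{t_1}\|u\|_{B^2}\dd t\lesssim\eps(1+t_1)^{5/2}.
\end{equation}
We also have $\|a\|_{L^\infty}\lesssim\eps$.

These bounds have two consequences on bounded time intervals. First, by interpolation $u$ is bounded in $L^2_tB^1$. So $\partial_t(a,m)$ is the divergence of a function bounded in $L^2_tL^3$, and by the product rules $\partial_t(a,u)$ is bounded in $L^1_tB^0$. Second, since $u=m-au$ with $au$ bounded in $L^{3/2}$, it follows that
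\begin{equation}\label{eq:lowj}
\|\dot\Delta_j(u(t)-u_0)\|_{L^3}\leq C(t)2^j\qquad(j\leq0),
\end{equation}
with $C(t)$ locally bounded on $[0,\infty)$. If $T^*$ were finite, each dyadic piece of $(a,u)(t)$ would converge in $L^3$ as $t\to T^*$. By \eqref{eq:besov} and \eqref{eq:lowj}, $(a,u)(t)$ would then converge in $\dot B^1_{3,1}\times\dot B^0_{3,1}$, and (L2) would extend the solution. Hence $T^*=\infty$.

Estimates \eqref{eq:decay} and \eqref{eq:carleson} hold for $(\bar a,\bar u)$ by Proposition \ref{prop:apriori}. They hold for $V$ by Lemma \ref{lem:rough}, because $B^1\subset L^\infty$, $B^2\subset W^{1,\infty}$ and $\int_{B(x,r)}|V|^2\lesssim r\|V\|_{L^3}^2$.

For general data, approximate in $B^1\times B^0$ by Schwartz functions. The approximate solutions $(a,m)$ are bounded in $L^2_tW^{1,3}$, with time derivatives bounded in $L^2_tW^{-1,3}$, on every bounded time interval. By the Aubin--Lions lemma a subsequence converges in $L^2_{\mathrm{loc}}$, and in the sense of distributions for each $t$. Since $\|a\|_{L^\infty}\lesssim\eps$, the limit solves \eqref{eq:cns}. By Fatou's lemma it satisfies \eqref{eq:decay}, \eqref{eq:carleson} and \eqref{eq:besov}. The two consequences above therefore hold for it too. The first, with \eqref{eq:besov}, gives continuity in $B^1\times B^0$. If $u_0\in\dot B^0_{3,1}$, then \eqref{eq:lowj} gives $u\in C_t\dot B^0_{3,1}$, and the equation gives $\partial_tu\in L^1_t\dot B^0_{3,1}$. The solution then lies in the uniqueness class of (L2). \qed

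\section{A counter-example for $p>3$}\label{sec:counter}

A converging spherical wave train shows that Theorem \ref{thm:main}, with the bound \eqref{eq:carleson}, does not extend to larger exponents.

\begin{prop}
Let $3<p<\infty$. There are no $\eps_0,C>0$ such that \eqref{eq:carleson} holds for every global smooth solution whose data have norm \eqref{eq:pure} equal to $\eps\leq\eps_0$.
\end{prop}

\begin{proof}
Suppose that there are, and fix a Schwartz function $a_0$. For small $\theta$, Proposition \ref{prop:apriori} and \eqref{eq:H7} show that the solution with data $(\theta a_0,0)$ is global and $O(\theta)$ in $H^7$. By Duhamel's formula it equals $\theta e^{tL}(a_0,0)+O(\theta^2)$ in $L^2$ on bounded time intervals. Letting $\theta\to0$, we find that the solution of \eqref{eq:lin} with $a(0)=a_0$ and $\partial_ta(0)=0$ satisfies \eqref{eq:carleson}, with $\eps$ equal to the norm \eqref{eq:pure} of $(a_0,0)$.

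Let $\psi\in C_c^\infty(-1,1)$ be real, even and non-zero, with integral zero. Put $\widehat\psi(\tau)=\int\psi(s)\cos(s\tau)\dd s$. For large $R$ take $a_0(x)=R^{-1}f(x/R)$, where
\[
f(x)=R^2\int\psi(R(s-1))\frac{\sin(s|x|)}{|x|}\dd s=R\,\widehat\psi(|x|/R)\frac{\sin|x|}{|x|}.
\]
The Fourier transform of $f$ is smooth and supported in $1/2\leq|\xi|\leq2$. Since $\widehat\psi(0)=0$, we have $|f(x)|\lesssim\langle x/R\rangle^{-2}$. Hence $\eps\lesssim\|f\|_{L^p}\lesssim R^{3/p}$.

At frequency $|\xi|=s$, the Fourier transform of $a^R(t,x)=Ra(R^2t,Rx)$ is that of $f$ multiplied by
\[
e^{-\nu s^2t/2}\Big(\cos\lambda t+\frac{\nu s^2}{2\lambda}\sin\lambda t\Big),\qquad\lambda=s\sqrt{R^2-\nu^2s^2/4}.
\]
For $|s-1|\leq1/R$ and $0\leq t\leq1$ this equals $e^{-\nu t/2}\cos(Rst)+O(1/R)$. So for $|x|\leq1$,
\[
a^R(t,x)=R\,e^{-\nu t/2}\,\widehat\psi(t)\cos(Rt)\frac{\sin|x|}{|x|}+O(1).
\]
Estimate \eqref{eq:carleson} with $T=R^2$ and $r=R$ now gives
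\[
R^2\lesssim\int_0^1\!\!\int_{B(0,1)}|a^R|^2\dd x\dd t\lesssim R^{6/p},
\]
which is false for large $R$ because $p>3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOT} A.~Azouani, E.~Olson and E.~S.~Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. \textbf{24} (2014), 277--304.

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Grundlehren Math. Wiss. 343, Springer, 2011.

\bibitem{Br} P.~Brenner, \emph{The Cauchy problem for symmetric hyperbolic systems in $L_p$}, Math. Scand. \textbf{19} (1966), 27--37.

\bibitem{CD} F.~Charve and R.~Danchin, \emph{A global existence result for the compressible Navier--Stokes equations in the critical $L^p$ framework}, Arch. Ration. Mech. Anal. \textbf{198} (2010), 233--271.

\bibitem{CMZ} Q.~Chen, C.~Miao and Z.~Zhang, \emph{Global well-posedness for compressible Navier--Stokes equations with highly oscillating initial velocity}, Comm. Pure Appl. Math. \textbf{63} (2010), 1173--1224.

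\bibitem{D00} R.~Danchin, \emph{Global existence in critical spaces for compressible Navier--Stokes equations}, Invent. Math. \textbf{141} (2000), 579--614.

\bibitem{D02} R.~Danchin, \emph{Zero Mach number limit in critical spaces for compressible Navier--Stokes equations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 27--75.

\bibitem{D14} R.~Danchin, \emph{A Lagrangian approach for the compressible Navier--Stokes equations}, Ann. Inst. Fourier \textbf{64} (2014), 753--791.

\bibitem{DH} R.~Danchin and L.~He, \emph{The incompressible limit in $L^p$ type critical spaces}, Math. Ann. \textbf{366} (2016), 1365--1402.

\bibitem{DG} B.~Desjardins and E.~Grenier, \emph{Low Mach number limit of viscous compressible flows in the whole space}, Proc. R. Soc. Lond. A \textbf{455} (1999), 2271--2279.

\bibitem{GV} J.~Ginibre and G.~Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. \textbf{133} (1995), 50--68.

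\bibitem{GW} Y.~Guo and Y.~Wang, \emph{Decay of dissipative equations and negative Sobolev spaces}, Comm. Partial Differential Equations \textbf{37} (2012), 2165--2208.

\bibitem{GSY} Z.~Guo, Z.~Song and M.~Yang, \emph{Global well-posedness for the 3D compressible Navier--Stokes equations in optimal Besov space}, preprint, 2025.

\bibitem{Ha} B.~Haspot, \emph{Existence of global strong solutions in critical spaces for barotropic viscous fluids}, Arch. Ration. Mech. Anal. \textbf{202} (2011), 427--460.

\bibitem{HZ} D.~Hoff and K.~Zumbrun, \emph{Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow}, Indiana Univ. Math. J. \textbf{44} (1995), 603--676.

\bibitem{K84} T.~Kato, \emph{Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions}, Math. Z. \textbf{187} (1984), 471--480.

\bibitem{K92} T.~Kato, \emph{Strong solutions of the Navier--Stokes equation in Morrey spaces}, Bol. Soc. Brasil. Mat. \textbf{22} (1992), 127--155.

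\bibitem{Kaw} S.~Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, doctoral thesis, Kyoto University, 1983.

\bibitem{KM} S.~Klainerman and M.~Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. \textbf{46} (1993), 1221--1268.

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Well-posedness for the Navier--Stokes equations}, Adv. Math. \textbf{157} (2001), 22--35.

\bibitem{MN} A.~Matsumura and T.~Nishida, \emph{The initial value problem for the equations of motion of viscous and heat-conductive gases}, J. Math. Kyoto Univ. \textbf{20} (1980), 67--104.

\bibitem{T92} M.~E.~Taylor, \emph{Analysis on Morrey spaces and applications to Navier--Stokes and other evolution equations}, Comm. Partial Differential Equations \textbf{17} (1992), 1407--1456.

\bibitem{T} M.~E.~Taylor, \emph{Partial differential equations III. Nonlinear equations}, second edition, Springer, 2011.

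\end{thebibliography}

\end{document}
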